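# Purely infinite, simple C\*-algebras and free products: classification without nuclearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unital, separable, exact, purely infinite, simple C\*-algebras that are KK-equivalent to nuclear ones are classified by KK-theory and a canonical completion, which is zero precisely in the nuclear case. The two invariants can be prescribed independently. For reduced free products of nuclear C\*-algebras with faithful normal states, the completion is the free product von Neumann algebra.

## Introduction.

The reduced free product
$$(\mathfrak A,\phi)=(A_1,\phi_1)*(A_2,\phi_2)$$
goes back to Voiculescu [36] and Avitzour [2]. It is a principal source of simple C\*-algebras that are exact without being nuclear. When $\phi$ is not a trace, $\mathfrak A$ is very often purely infinite. Dykema and Rørdam [8] proved this for certain non-faithful states, Dykema [7] gave the first examples with faithful states, and more were found in [6]. It is now known to hold whenever Avitzour's condition does [11], [15].

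Kirchberg [20] and Phillips [25] classified the separable, nuclear, purely infinite, simple C\*-algebras by KK-theory. This theory does not carry over as it stands to non-nuclear algebras: some of the examples in [8] are not approximately divisible, so they do not absorb $\mathcal O_\infty$ tensorially. The question is what must be added to KK-theory. In the tracial setting, Hirshberg and Phillips [17] recently identified various infinite free products with one another, and Elliott, Li and Niu [10] classified a large family of free products of nuclear algebras. Their arguments apply uniqueness theorems to nuclear free factors, and so require a free product decomposition.

In this paper we answer the question for the class $\mathcal P$ of all unital, separable, exact, purely infinite, simple C\*-algebras that are KK-equivalent to nuclear ones. The last condition holds, in particular, under the UCT. Declare a bounded sequence in $A$ to tend to zero if the compressions of $A$ by it and by its adjoint are asymptotically nuclear. Completing $A$ accordingly gives a C\*-algebra $\widehat A$, which is zero exactly when $A$ is nuclear. Theorem 3.1 states that, for $A,B\in\mathcal P$,
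$$A\cong B\quad\Longleftrightarrow\quad \widehat A\cong\widehat B\ \text{ and there is a KK-equivalence taking }[1_A]\text{ to }[1_B].$$
By Theorem 4.2, every completion occurs together with every KK-class. So an algebra in $\mathcal P$ amounts to a Kirchberg algebra and a completion, with no relation between the two.

Some consequences do not mention $\widehat A$ (Corollary 4.3). Every $A\in\mathcal P$ is isomorphic to its own reduced free product with $\mathcal O_\infty$. Thus Kirchberg's absorption theorem survives in free form, and every algebra in $\mathcal P$ arises from a free product construction. Ozawa's theorem that purely infinite, simple algebras are selfless [24] is an ultrapower relative of this statement. Also, under the UCT, every unital automorphism of $K_*(A)$ is induced by an automorphism of $A$.

Theorem 6.1 computes the completion of $\mathfrak A$ when the $A_i$ are nuclear and the $\phi_i$ are faithful on the von Neumann algebras they generate. It is the free product von Neumann algebra. Consequently, two purely infinite, simple free products of this kind are isomorphic if and only if their von Neumann algebras are isomorphic and they are unitally KK-equivalent. Nothing is assumed about the modular groups, and the UCT is not needed. (See Examples 6.3.) We do not compute $\widehat A$ in general, nor do we classify the factors that occur.

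The proof of Theorem 3.1 follows the trace-kernel method of Schafhauser [30], [31] and of [5], which Bouwen and Gabe [3] adapted to Kirchberg algebras, and it uses Szabó's uniqueness theorem [34]. The new points are the choice of the quotient $\widehat A$, and the fact that an abstract isomorphism of completions has lifts with nuclear compressions. Theorem 6.1 rests on an inequality for relative entropy along a free Brownian motion. This was suggested by Frączyk's entropy support maps for Bernoulli shifts [12]. We combine it with the deformation of Ioana, Peterson and Popa [19].

## §1. Notation.

**1.1.** Throughout, $C=C^*(\mathbb F_\infty)$ is the full C\*-algebra of the free group on countably many generators. We write $a$ for $a\otimes1$, $\mathbb K$ for the compact operators, and $\mathbf M(J)$ for the multiplier algebra of $J$. Put $B_\infty=\ell^\infty(B)/c_0(B)$, and let $\iota_B:B\to B_\infty$ be the inclusion as constant sequences. Since $C$ has the lifting property, the canonical map $B_\infty\otimes_{\max}C\to(B\otimes_{\max}C)_\infty$ is injective [26].

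**1.2.** The class $\mathcal P$ consists of the unital, separable, exact, purely infinite, simple C\*-algebras that are KK-equivalent to a separable nuclear C\*-algebra. A KK-equivalence is *unital* if it preserves the $K_0$-class of the unit. For non-separable $X$, the group $KK^*(A,X)$ is the inductive limit over the separable subalgebras of $X$.

**1.3.** Let $0\to J\to E\to A\to0$ be an extension of separable C\*-algebras, with $J$ nonzero and stable and $A$ KK-equivalent to a nuclear algebra. A completely positive contractive (c.p.c.) section $\phi$ is *weakly nuclear* if $x^*\phi(\cdot)x:A\to J$ is nuclear for all $x\in J$. Let $E^\dagger$ be $E$ with a new unit adjoined. Call the extension *large* if, for each $x\in E^\dagger\setminus J$, the algebra $\overline{xJx^*}$ contains a stable subalgebra that is full in $J$.

Large extensions absorb all weakly nuclear trivial extensions [9], [13], and $KK^*_{\rm nuc}(A,J)=KK^*(A,J)$ [33]. We use the following consequences for a large extension. For (E1) and (E2) see [30] and [31, §2]. Statement (E3) is the nuclear case of [34, Theorem C].

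- **(E1)** If there is a weakly nuclear c.p.c. section and the class of the extension in $KK^1(A,J)$ is zero, then there is a weakly nuclear homomorphic section.
- **(E2)** If $\phi$ is a weakly nuclear homomorphic section, then every element of $KK(A,J)$ is the class of a Cuntz pair $[\psi,\phi]$, where $\psi$ is another such section.
- **(E3)** If $\phi,\psi$ are such sections and $[\psi,\phi]=0$, then there are unitaries $w_n\in1+J$ with $w_n\phi(a)w_n^*\to\psi(a)$ for all $a\in A$.

**1.4.** A state on a unital C\*-algebra is *normally faithful* if its GNS representation is faithful and its normal extension to the generated von Neumann algebra is faithful. Faithful traces and faithful KMS states are examples. We write $A^\circ$ for the kernel of the state and $\Omega$ for the GNS vector.

## §2. A completion.

**Definition 2.1.** For a separable C\*-algebra $A$, let
$$\mathcal I(A)=\ker\big(A\otimes_{\max}C\to A\otimes_{\min}C\big).$$
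Then $A$ acts on $\mathcal I(A)$ by multipliers. A bounded sequence $(x_n)$ converges *strictly* to $x\in\mathbf M(\mathcal I(A))$ if $(x_n-x)y\to0$ and $(x_n-x)^*y\to0$ for every $y\in\mathcal I(A)$. Let $\widehat A$ be the set of strict limits of bounded sequences from $A$. An isomorphism $\widehat A\cong\widehat B$ always means a \*-isomorphism that is a homeomorphism of the unit balls in their strict topologies.

Let $D(A)\subseteq A_\infty$ consist of the strictly convergent sequences, and let $J(A)$ consist of those with limit zero. Then $J(A)$ is hereditary in $A_\infty$, and we have an extension
$$0\to J(A)\to D(A)\xrightarrow{\ q\ }\widehat A\to0 .$$
So $\widehat A$ is a C\*-algebra, and each contraction in it is a strict limit of contractions from $A$. On bounded sets the strict topology is given by $\|xy_0\|+\|x^*y_0\|$, where $y_0\in\mathcal I(A)$ is strictly positive. A diagonal argument therefore shows that the unit ball of $\widehat A$ is strictly closed.

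**Lemma 2.2.** *Let $A$ be exact. A completely positive map $\rho:A\to X$ is nuclear if and only if $\rho\otimes\mathrm{id}:A\otimes_{\max}C\to X\otimes_{\max}C$ vanishes on $\mathcal I(A)$.*

*Proof.* By [4, §3.8], $\rho$ is nuclear if and only if $\rho\otimes\mathrm{id}:A\otimes_{\min}C'\to X\otimes_{\max}C'$ is continuous for every separable unital $C'$. Write $C'=C/L$. If continuity holds for $C$, we get a map $A\otimes_{\min}C\to X\otimes_{\max}C'$ that vanishes on $A\otimes_{\min} L$. By exactness it descends to $A\otimes_{\min}C'$. ∎

Thus, for exact $A$, we have $\widehat A=0$ if and only if $A$ is nuclear. By 1.1, an element $x\in A_\infty$ belongs to $J(A)$ if and only if $a\mapsto x^*ax$ and $a\mapsto xax^*$ are nuclear.

**Lemma 2.3.** *Let $A_0$ be a hereditary subalgebra of a separable C\*-algebra $A$, with an approximate unit tending strictly to $1$. Then $\mathcal I(A_0)=\mathcal I(A)$ and $\widehat{A_0}=\widehat A$. This applies if $A_0$ is an ideal and $A/A_0$ is nuclear.*

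*Proof.* The algebra $A_0\otimes_{\max}C$ is a hereditary subalgebra of $A\otimes_{\max}C$ [4, §3.6], and $\mathcal I(A_0)$ is its intersection with $\mathcal I(A)$. If $(e_n)$ is the approximate unit, then $e_nye_n\to y$ for $y\in\mathcal I(A)$, and $e_nae_n\to a$ strictly for $a\in A$. This proves the first assertion. If $A/A_0$ is nuclear, then $\mathcal I(A)$ maps to zero in $(A/A_0)\otimes_{\max}C$, so it lies in $A_0\otimes_{\max}C$. ∎

**Lemma 2.4.** *Let $A$ be unital, separable, purely infinite and simple. There are isometries $s_n\in A$ with orthogonal ranges such that $\sum s_ns_n^*=1$ strictly. Consequently $\widehat A\cong\widehat{A\otimes\mathbb K}$.*

*Proof.* Let $\omega$ be a pure state. By excision [1] and real rank zero, there are nonzero projections $p_k$ with $\|p_kap_k-\omega(a)p_k\|\to0$ for all $a$. The slice map $\omega\otimes\mathrm{id}$ vanishes on $\mathcal I(A)$, so $p_kyp_k\to0$ for $y\in\mathcal I(A)$. Hence $p_k\to0$ strictly.

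Put $e_0=1$. Given a nonzero projection $e_{n-1}$, choose an isometry $t$ whose range is properly contained in $e_{n-1}$. Choose $k$ with $\|tp_kt^*y_0\|<1/n$, and then a nonzero projection $e_n\le tp_kt^*$ of class $[e_{n-1}]-[1]$. The nonzero projection $e_{n-1}-e_n$ has class $[1]$, so it is the range of an isometry $s_n$. Moreover $e_n\to0$ strictly. The elements $s_mas_n^*$ span a hereditary copy of $A\otimes\mathbb K$, to which Lemma 2.3 applies. ∎

## §3. Classification.

**Theorem 3.1.** *Let $A,B\in\mathcal P$. Suppose that $\widehat A\cong\widehat B$ and that $\kappa\in KK(A,B)$ is a unital KK-equivalence. Then there is an isomorphism $A\to B$ inducing $\kappa$ on K-theory. Hence $A\cong B$ if and only if $\widehat A\cong\widehat B$ and $A$ and $B$ are unitally KK-equivalent.*

*Proof.* If $\widehat A=0$, both algebras are nuclear and this is the Kirchberg–Phillips theorem. Otherwise identify $\widehat A$ and $\widehat B$ with one algebra $\mathcal M$. By simplicity, $A$ and $B$ are unital subalgebras of $\mathcal M$.

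Consider all pairs of commuting representations of $\mathcal M$ and $C$ in which the first is continuous from the strict topology on the unit ball to the strong topology. Let $\mathcal N$ be the completion of $\mathcal M\odot C$ in the supremum of the resulting seminorms.

**Claim 3.1a.** *The map $A\otimes_{\max}C\to\mathcal N$ is isometric. For $x\in\mathcal M$ and $y\in\mathcal I(A)$, the product $xy$ in $\mathcal N$ is the multiplier product in $\mathcal I(A)$. The same holds for $B$.*

*Proof.* A nondegenerate representation of $\mathcal I(A)$ gives a pair of the kind considered. In particular $\mathcal M$ has a faithful continuous representation, so the norm of $\mathcal N$ dominates the minimal norm. Every representation of $A\otimes_{\max}C$ is the sum of one that is nondegenerate on $\mathcal I(A)$ and one that factors through $A\otimes_{\min}C$. This proves the first assertion. For the second, take a bounded sequence $x_n\in A$ tending strictly to $x$. Then $x_ny$ converges in norm to the multiplier product, and it converges strongly to $xy$ in each representation defining $\mathcal N$. □

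Write $D=D(B)$ and $J=J(B)$, and regard $D$ as the upper left corner of $M_2(D)$. A *lift* is a c.p.c. map $\phi:A\to M_2(D)$ with $q\phi(a)=a\oplus0$ for all $a$. By 1.1 and Claim 3.1a it induces
$$\phi^C:A\otimes_{\max}C\to M_2(B_\infty)\otimes_{\max}C\subseteq M_2(\mathcal N_\infty).$$
Call $\phi$ *admissible* if $\phi^C(y)$ is the constant sequence $y\oplus0$ for every $y\in\mathcal I(A)$.

**Claim 3.1b.** *There is an admissible lift.*

*Proof.* Let $V\subseteq A$ be a finite dimensional operator system. The weak closure of $B$ in $\mathcal I(B)^{**}$ is a direct summand of $B^{**}$, and it contains $\mathcal M$. Exact algebras are locally reflexive [4, Chapter 9], so there is a net of c.p.c. maps $V\to B$ converging pointwise weak\* to the inclusion of $V$ in this summand. After multiplication by an element of $\mathcal I(B)$, the convergence is weak convergence in $\mathcal I(B)$. Taking convex combinations, we get c.p.c. maps $\theta_m:V\to B$ with $\theta_m(a)\to a$ strictly for $a\in V$.

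Let $w\in V\odot C$, and let $\pi$ be any representation of $\mathcal N$ on a Hilbert space $H$. By Claim 3.1a, the closed span $H_0$ of $\pi(\mathcal I(A))H+\pi(\mathcal I(B))H$ is invariant, and $\pi((\theta_m\otimes\mathrm{id})w)\to\pi(w)$ strongly on $H_0$. On $H_0^\perp$ both ideals act as zero, so there these operators all have norm at most $\|w\|_{\min}$. Therefore
$$\limsup_m\big|f\big((\theta_m\otimes\mathrm{id})w-w\big)\big|\le2\|f\|\,\|w\|_{\min}\qquad(f\in\mathcal N^*).$$
Given nonzero $w_1,\dots,w_n\in V\odot C$, apply the Hahn–Banach theorem in $\mathcal N^n$ with the norm $\max_k\|z_k\|/\|w_k\|_{\min}$. It gives a convex combination $\theta$ of any prescribed tail of $(\theta_m)$ such that
$$\|(\theta\otimes\mathrm{id})w_k-w_k\|\le3\|w_k\|_{\min}\qquad(k\le n).$$

Now let $V$ increase through a sequence with dense union, and let the $w_k$ run through a dense subset of $A\otimes_{\max}C$. The resulting maps $\theta$ define a lift $\phi:A\to D$ with $\|\phi^C(w)-w\|\le3\|w\|_{\min}$ for all $w\in A\otimes_{\max}C$. This lift is admissible. □

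**Claim 3.1c.** *Let $\phi$ be an admissible lift.*

(i) *For $x\in M_2(J)$, the map $x^*\phi(\cdot)x:A\to M_2(J)$ is nuclear.*

(ii) *Let $\psi$ be a lift such that $\psi-\phi$ takes values in a C\*-subalgebra $J_0\subseteq M_2(J)$, and suppose that $x^*\psi(\cdot)x$ is nuclear for every $x\in J_0$. Then $\psi$ is admissible.*

*Proof.* The strict topologies coming from $A$ and from $B$ agree. So $x^*(y\oplus0)=0$ for $x\in M_2(J)$ and $y\in\mathcal I(A)$, by Claim 3.1a. By Lemma 2.2, the map in (i) is nuclear into $M_2(B_\infty)$, hence into the hereditary subalgebra $M_2(J)$.

For (ii), let $y\in\mathcal I(A)$. The element $d=\psi^C(y)-\phi^C(y)$ lies in the closure of $J_0\odot C$, and $x^*dx=0$ for all $x\in J_0$. Letting $x$ run through an approximate unit gives $d=0$. □

**Claim 3.1d.** *Given finitely many admissible lifts and a separable subset of $M_2(D)$, there is a separable unital subalgebra $D_0\subseteq M_2(D)$, containing that subset and the ranges of the lifts, with the following properties. The ideal $J_0=D_0\cap M_2(J)$ is stable, the extension*
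$$0\to J_0\to E\to A\to0,\qquad E=\{x\in D_0: q(x)\in A\oplus0\},$$
*is large, and the given lifts are weakly nuclear sections of it.*

*Proof.* Let $h\in M_2(D)_+$ with $q(h)\ne0$, and let $c\in M_2(J)_+$. Choose positive representing sequences. Then $\liminf\|h_n\|>0$, so there is a bounded sequence $t_n\in M_2(B)$ with $t_n^*h_nt_n=1$ for large $n$. Let $s_k$ be as in Lemma 2.4, for $M_2(B)$. If $k(n)$ grows fast enough, then $s_{k(n)}^*t_n^*y\to0$ for all $y\in\mathcal I(M_2(B))$. Thus $r=(t_ns_{k(n)}c_n^{1/2})_n$ belongs to $M_2(J)$, and $r^*hr=c$.

Construct an increasing sequence of separable subalgebras, starting with one that meets $M_2(J)$ nontrivially. At each stage adjoin such an $r$ for each pair $((h-\epsilon)_+,c)$ with $q((h-\epsilon)_+)\neq0$, where $h$ and $c$ range over countable dense sets and $\epsilon>0$ is rational. Adjoin also the ranges of maps witnessing Claim 3.1c(i), for a countable dense set of $x$. In the closed union $D_0$ the lifts are weakly nuclear, and
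$$c\precsim h\ \text{ in }D_0\qquad\text{whenever } c\in(J_0)_+\text{ and }h\in(D_0)_+\setminus J_0. \tag{1}$$

Fix such an $h$ and put $L=\overline{hJ_0h}$. By (1), $L$ is full in $J_0$. Suppose that $c\in L_+$ satisfies $ec=c$ for a positive contraction $e\in L$. Put $h'=(1-e)h(1-e)$, which is not in $J_0$. By (1) there are $r\in\overline{D_0c}$ with $r^*h'r$ arbitrarily close to $c$. Then $x=h'^{1/2}r$ lies in $L$, the element $x^*x$ is close to $c$, and $cx=0$. By the criterion of Hjelmborg and Rørdam [18], $L$ is stable. Taking $h=1$ shows that $J_0$ is stable. Since $E^\dagger=E+\mathbb C1\subseteq D_0$, the extension is large. □

**Claim 3.1e.** (i) *Two admissible homomorphic lifts with the same class in $KK(A,B_\infty)$ are approximately unitarily equivalent by unitaries in $1+M_2(J)$.*

(ii) *There is an admissible lift that is a unital homomorphism $A\to D$ and has class $\kappa\otimes[\iota_B]$ in $KK(A,B_\infty)$.*

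*Proof.* The hereditary subalgebra $J\subseteq B_\infty$ contains the projection $(s_ns_n^*)_n$, which is equivalent to $1$. So $X\cap J$ is full and hereditary in $X$ for all sufficiently large separable $X\subseteq B_\infty$. Hence
$$KK^*(A,J)\to KK^*(A,B_\infty)\quad\text{is an isomorphism.} \tag{2}$$

For lifts $\phi,\psi$ as in (i), the class $[\psi,\phi]\in KK(A,J)$ maps to $[\psi]-[\phi]=0$. It therefore vanishes in $KK(A,J_0)$ for a large enough $D_0$ as in Claim 3.1d, and (E3) proves (i). This argument applies also with $\mathbb C$ in place of $A$, where all lifts are admissible.

For (ii), apply Claim 3.1d to the lift from Claim 3.1b. The class of the extension maps to zero in $KK^1(A,E)$, by the six-term exact sequence, and hence in $KK^1(A,B_\infty)$. By (2), it is zero once $D_0$ has been enlarged. Now (E1) gives a weakly nuclear homomorphic section $\phi_0$, which is admissible by Claim 3.1c(ii).

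By (2), the class $\kappa\otimes[\iota_B]-[\phi_0]$ comes from $KK(A,J_0)$, after a further enlargement. Then (E2) and Claim 3.1c(ii) give an admissible homomorphic lift $\phi$ of class $\kappa\otimes[\iota_B]$.

Since $\kappa$ is unital, the projections $\phi(1)$ and $1\oplus0$ have the same class in $K_0(B_\infty)$. By (i) for $\mathbb C$, they are approximately conjugate, and hence conjugate, by a unitary in $1+M_2(J)$. Such a conjugation preserves admissibility and the KK-class. □

Compression and polar decomposition show that, in (i), two *unital* lifts into $D$ are approximately unitarily equivalent in $B_\infty$.

**Claim 3.1f.** *There is a unital homomorphism $\gamma:A\to B$ with $[\iota_B\gamma]=\kappa\otimes[\iota_B]$, having unitary conjugates $\gamma_k$ such that $(\gamma_k)_k$ is an admissible lift.*

*Proof.* Let $\phi=(\phi_n)$ be as in Claim 3.1e(ii). For any sequence of indices $r(n)\to\infty$, the lift $(\phi_{r(n)})_n$ is admissible and again has class $\kappa\otimes[\iota_B]$. So any two such reindexings are approximately unitarily equivalent. It follows that, for each finite $F\subseteq A$ and $\epsilon>0$, there is $n_0$ such that for all $m,n\ge n_0$ some unitary $w\in B$ satisfies
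$$\|w\phi_m(a)w^*-\phi_n(a)\|<\epsilon\qquad(a\in F).$$
Indeed, a sequence of counterexamples $(m,n)$ would give two inequivalent reindexings. Hence we can choose $n_k\to\infty$ and unitaries $u_k\in B$ such that $u_k\phi_{n_k}(\cdot)u_k^*$ converges pointwise in norm. The limit $\gamma$ is a unital homomorphism. Put $\gamma_k=u_k^*\gamma(\cdot)u_k$. Then $(\gamma_k)_k$ and $(\phi_{n_k})_k$ are the same map into $B_\infty$. □

Interchange $A$ and $B$ to obtain $\gamma':B\to A$ and $(\gamma'_l)$ from $\kappa^{-1}$. For fixed $k$, as $l\to\infty$, we have $\gamma_l'\gamma_k(a)\to\gamma_k(a)$ strictly. Also $(\gamma_l'\gamma_k\otimes\mathrm{id})y\to(\gamma_k\otimes\mathrm{id})y$ in norm for $y\in\mathcal I(A)$, because $(\gamma_k\otimes\mathrm{id})y\in\mathcal I(B)$. So if $l(k)$ grows fast enough, then $(\gamma'_{l(k)}\gamma_k)_k$ is an admissible lift of $A$ into $D(A)$. It is unitarily equivalent to $\iota_A\gamma'\gamma$, whose class is
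$$(\gamma'_\infty)_*\big(\kappa\otimes[\iota_B]\big)=\kappa\otimes[\iota_A\gamma']=[\iota_A].$$
The lift $\iota_A$ is admissible as well. By Claim 3.1e(i), $\gamma'\gamma$ is approximately unitarily equivalent to $\mathrm{id}_A$. Likewise $\gamma\gamma'$ is approximately unitarily equivalent to $\mathrm{id}_B$.

Elliott's intertwining argument [29, Corollary 2.3.4] now gives an isomorphism approximately unitarily equivalent to $\gamma$. It induces $\kappa$ on K-theory, since $K_*(B)\to K_*(B_\infty)$ is injective. ∎

## §4. The range of the invariant.

Let $R$ be a unital, separable C\*-algebra, represented faithfully and unitally on a separable Hilbert space $H$, with no nonzero compact operators in its image. Let $\mathcal T$ be the Toeplitz–Pimsner algebra of the correspondence $H\otimes R$. It is universally generated by $R$ and elements $s(\xi)$, linear in $\xi\in H$, with
$$s(\eta)^*s(\xi)=\langle\xi,\eta\rangle1,\qquad as(\xi)=s(a\xi)\quad(a\in R).$$
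It acts faithfully on the Fock module $\mathcal F\otimes R$, where $\mathcal F=\bigoplus_{n\ge0}H^{\otimes n}$. Kumjian [22] showed that $\mathcal T$ is simple and purely infinite, and that $R\to\mathcal T$ is a KK-equivalence. If $R$ is exact, then so is $\mathcal T$ [4, §4.6].

**Lemma 4.1.** $\widehat{\mathcal T}\cong\widehat{\mathbb K\otimes R}$.

*Proof.* Put $R_C=R\otimes_{\max}C$. By the universal property, $\mathcal T\otimes_{\max}C$ is the Toeplitz–Pimsner algebra of $H\otimes R_C$, where $R$ acts on $H$ and $C$ acts on $R_C$. This left action factors through $R\otimes_{\min}C$. So on the Fock module $\mathcal F\otimes R_C$, an element $y\in\mathcal I(R)$ acts as $e\otimes y$, where $e$ is the vacuum projection.

The ideal generated by these elements is $\mathbb K(\mathcal F)\otimes\mathcal I(R)$. The quotient by it is the Toeplitz–Pimsner algebra of $H\otimes(R\otimes_{\min}C)$, whose Fock representation identifies it with $\mathcal T\otimes_{\min}C$. Hence
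$$\mathcal I(\mathcal T)=\mathbb K(\mathcal F)\otimes\mathcal I(R)=\mathcal I(\mathbb K\otimes R),$$
and $\mathcal T$ acts on this ideal through $\mathcal T\subseteq\mathbf M(\mathbb K\otimes R)$. Using an approximate unit of $\mathbb K\otimes R$, we get $\widehat{\mathcal T}\subseteq\widehat{\mathbb K\otimes R}$.

Conversely, if $(\xi_i)$ is an orthonormal basis of $H$, then $1-\sum_{i\le n}s(\xi_i)s(\xi_i)^*$ tends strictly to $e\otimes1$. Multiplying by elements of $\mathcal T$, we see that $\widehat{\mathcal T}$ contains the image of $\mathbb K\otimes R$. ∎

**Theorem 4.2.** *Let $A\in\mathcal P$, and let $P$ be any unital, separable, nuclear C\*-algebra. Then there is $B\in\mathcal P$ with $\widehat B\cong\widehat A$ that is unitally KK-equivalent to $P$.*

*Proof.* Choose a separable nuclear $P'$ that is KK-equivalent to the suspension of $A$. Choose an extension $0\to\mathbb K\otimes A\to R_1\to P'\to0$ representing an invertible element of $KK^1(P',A)$. It is semisplit, so $R_1$ is exact and KK-contractible.

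Let $P$ act unitally on $\ell^2$, hence by multipliers on $\mathbb K\otimes R_1$. Form the corresponding unital split extension
$$0\to\mathbb K\otimes R_1\to R\to P\to0 .$$
Then $R$ is exact, and the splitting $P\to R$ is a unital KK-equivalence. Let $B$ be the algebra $\mathcal T$ constructed from $R$. Then $B\in\mathcal P$, and $B$ is unitally KK-equivalent to $P$. Finally, $\mathbb K\otimes R$ has an ideal isomorphic to $\mathbb K\otimes A$ with nuclear quotient. Lemmas 4.1, 2.3 and 2.4 give $\widehat B\cong\widehat A$. ∎

**Corollary 4.3.** (i) *Isomorphism classes in $\mathcal P$ correspond bijectively to pairs consisting of an isomorphism class of unital Kirchberg algebras and an isomorphism class of completions of algebras in $\mathcal P$.*

(ii) *If $A\in\mathcal P$ and $\omega$ is any state on $A$, then $A$ is isomorphic to the reduced free product $(A,\omega)*(\mathcal O_\infty,\omega_0)$, where $\omega_0$ is the Fock vacuum state.*

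(iii) *Let $A\in\mathcal P$ satisfy the UCT. Then every automorphism of $(K_0(A),[1],K_1(A))$ is induced by an automorphism of $A$. For nonzero projections $p,p'\in A$, we have $pAp\cong p'Ap'$ if and only if an automorphism of $K_0(A)$ takes $[p]$ to $[p']$.*

*Proof.* Each algebra in $\mathcal P$ is unitally KK-equivalent to a unital Kirchberg algebra, unique up to isomorphism [29, §8.4]. So (i) follows from Theorems 3.1 and 4.2.

The free product in (ii) is the algebra $\mathcal T$ for $R=A$ and $H=L^2(A,\omega)\otimes\ell^2$; see [32] or [4, §4.8]. Apply Lemmas 4.1 and 2.4 and Theorem 3.1.

For (iii), the UCT lifts isomorphisms of K-theory to KK-equivalences. All nonzero corners of $A$ are stably isomorphic, so they have isomorphic completions by Lemma 2.4. Apply Theorem 3.1. ∎

## §5. An entropy estimate.

Let $M$ be a von Neumann algebra with separable predual and a faithful normal state $\phi$, and let $A\subseteq M$ be a unital C\*-subalgebra. Let $(\Gamma,\tau)$ be generated by two free semicircular Brownian motions $(S^1_t)$ and $(S^2_t)$, $0\le t\le1$. Form the von Neumann algebra free product
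$$(N,\phi)=(M,\phi)*(\Gamma,\tau).$$
Let $N_t$ be generated by $M$ and the variables up to time $t$, and let $E_t:N\to N_t$ be the $\phi$-preserving conditional expectation. Thus $N_0=M$.

A *module* is a separable Hilbert space $\mathcal H$ with a normal unital representation of $N$ and a commuting unital representation of $C$. For $\xi\in\mathcal H$, let $\omega_\xi$ be the vector functional on $N$.

We write $S(\omega\|\psi)$ for Araki's relative entropy of normal positive functionals, which is $\operatorname{Tr}\,\omega(\log\omega-\log\psi)$ for matrices. We use its monotonicity and lower semicontinuity, the chain rule for conditional expectations, and Donald's identity; see [23, Chapter 5]. Put
$$\mathcal E(\omega)=S(\omega\,\|\,\omega\circ E_0)\ge0,\qquad F(\xi)=\mathcal E(\omega_\xi)^{1/2}.$$

**Proposition 5.1.** *Let $u\in A\odot\mathbb C[\mathbb F_\infty]$ satisfy $0\le u\le1$ in $A\otimes_{\max}C$ and $\|u\|_{\min}\le1/16$. Let $h(t)=\max(2t-1,0)$. There is a constant $K$ such that*
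$$F(h(u)\xi)\le K\|\xi\|$$
*for every vector $\xi$ in every module.*

*Proof.* Call a normal positive functional $\psi$ *flat* if $\psi=\psi\circ E_0$. If $\omega\le\psi$ with $\psi$ flat and faithful, then the chain rule gives
$$\mathcal E(\omega)=S(\omega\|\psi)-S(\omega|_M\|\psi|_M)\le\omega(1)\log\frac{\psi(1)}{\omega(1)}. \tag{3}$$
Faithfulness can always be arranged by adding a multiple of $\phi$ to $\psi$.

Suppose that $\sigma=\omega+\omega'$ is dominated by a flat functional. By (3) and Donald's identity, $\mathcal E(\omega)+\mathcal E(\omega')-\mathcal E(\sigma)$ is the value of $S(\omega\|\sigma)+S(\omega'\|\sigma)$ on $N$ minus its value on $M$. Both values lie in $[-\sigma(1)\log2,\,0]$. Hence
$$\mathcal E(\omega)+\mathcal E(\omega')\le\mathcal E(\sigma)+\sigma(1)\log2. \tag{4}$$

For $s<t$ and a module $\mathcal H$, let $\mathcal H_{s,t}$ be the Hilbert space obtained from $(N_t\cap\ker E_s)\odot\mathcal H$ with the inner product
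$$\langle x\otimes\xi,x'\otimes\xi'\rangle=\langle E_s(x'^*x)\xi,\xi'\rangle .$$
Here $A$ acts on the first factor and $C$ on the second.

**Claim 5.1a.** *Every $y\in A\odot C$ acts on $\mathcal H_{s,t}$ with norm at most $\|y\|_{\min}$.*

*Proof.* The algebra $N_t$ is the free product of $N_s$ and the algebra generated by the increments in $[s,t]$. So $\mathcal H_{s,t}$ is spanned by vectors $xv\otimes\xi$, where $x\in N_s$ and $v$ is a reduced word whose first and last letters belong to the second algebra. By freeness,
$$E_s\big((x'v')^*xv\big)=\phi(x'^*x)\,\phi(v'^*v)\,1.$$
Thus $\mathcal H_{s,t}\cong L^2(N_s)\otimes W\otimes\mathcal H$ for a Hilbert space $W$, with $A$ acting on the first factor and $C$ on the last. □

Let $N^\flat$ be the \*-algebra generated by $M$ and the $S^i_t$, and let $\mathcal J$ be the modular conjugation of $(N,\phi)$. The norm closure $\mathcal R$ of $\mathcal JN^\flat\mathcal J\odot B(\ell^2)$ is weakly dense in the commutant of $N$ on $L^2(N)\otimes\ell^2$. Call a module *smooth* if it is $L^2(N)\otimes\ell^2$ and $C$ acts through $\mathcal R$. In a smooth module, the span $\mathcal D$ of $M\mathcal R(\Omega\otimes\delta_1)$ is dense and invariant under $A\odot C$.

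**Claim 5.1b.** *For $\xi\in\mathcal D$ there is a flat $\psi_0\ge\omega_\xi$ such that, for each $\epsilon>0$,*
$$-\epsilon\psi_0\le\omega_\xi\circ E_t-\omega_\xi\circ E_s\le\epsilon\psi_0$$
*whenever $|t-s|$ is sufficiently small.*

*Proof.* Let $b\in N^\flat$ and $s<t$. Delete the increment over $[s,t]$ from each Brownian variable occurring in $b$. This changes $b$ by $O(\sqrt{t-s})$ in norm, and gives an element on which $E_s$ and $E_t$ agree. So $t\mapsto E_t(b)$ is uniformly norm continuous, and the same holds for $b$ in the norm closure of $N^\flat$.

Write $\xi=\sum_ka_kx_k(\Omega\otimes\delta_1)$, with $a_k\in M$ and $x_k\in\mathcal R$. Let $\mathcal Jb_{kl}\mathcal J$ be the $(1,1)$ entry of $x_l^*x_k$. For $z\in N_+$,
$$\omega_\xi(E_tz)=\sum_{k,l}\big\langle a_l^*za_k\,\mathcal JE_t(b_{kl})\mathcal J\,\Omega,\Omega\big\rangle .$$
For every $b\in N$,
$$|\langle a_l^*za_k\,\mathcal Jb\mathcal J\,\Omega,\Omega\rangle|\le\|b\|\,\phi(a_k^*za_k)^{1/2}\phi(a_l^*za_l)^{1/2}.$$
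So a multiple of $\sum_k\phi(a_k^*\cdot a_k)$ serves as $\psi_0$. □

**Claim 5.1c.** *Let $y=\sum_{i=1}^m\mu_i\,a_i\otimes c_i$, with unitaries $a_i\in A$ and $c_i\in C$. There is a constant $K_y$ such that, in every smooth module,*
$$F(y\xi)\le2\|y\|_{\min}F(\xi)+K_y\|\xi\|\qquad(\xi\in\mathcal D).$$

*Proof.* Let $\xi\ne0$, and put $L=\sum|\mu_i|$. By Claim 5.1b, there are a flat $\psi$ with $\psi(1)\le\|\xi\|^2$ and a partition $0=t_0<\dots<t_n=1$ with the following property. Writing $E_{(j)}=E_{t_j}$, we have
$$-\psi\le\omega\circ E_{(j+1)}-\omega\circ E_{(j)}\le\psi\qquad\text{for }\omega=\omega_\xi,\ \omega_{y\xi}\text{ and all }j. \tag{5}$$

Consider families $z=(z_j)_{0\le j<n}$, where $z_j:(0,\infty)\to N_{t_{j+1}}$ is a compactly supported step function. Put $z^\circ=(z_j-E_{(j)}z_j)_j$. For $\omega$ dominated by a flat functional, define
$$\ell_\omega(z)=\sum_j\int_0^\infty\frac{\operatorname{Re}\omega(z^\circ_j)}{1+\lambda}\,\frac{d\lambda}\lambda,$$
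$$\|z\|_\omega^2=\sum_j\int_0^\infty\Big(\omega(z_j^*z_j)+\lambda^{-1}\omega E_{(j)}(z_jz_j^*)\Big)\frac{d\lambda}\lambda .$$
Define $|z|_\omega^2$ like $\|z\|_\omega^2$, but with $\omega E_{(j)}(z_j^*z_j)$ as the first term.

By the chain rule, $\mathcal E(\omega)=\sum_jS(\omega\circ E_{(j+1)}\|\omega\circ E_{(j)})$, and the $j$th term may be computed on $N_{t_{j+1}}$. Apply Kosaki's variational formula [21] to each term, writing its variable as $x(\lambda)=\frac\lambda{1+\lambda}+z_j(\lambda)$. This gives
$$\mathcal E(\omega)=\sup_z\big(2\ell_\omega(z)-\|z\|_\omega^2\big). \tag{6}$$
In particular, $\mathcal E$ is subadditive. Also, $\ell_\omega$ is represented by a vector $z_\omega$ of norm $\mathcal E(\omega)^{1/2}$ in the real Hilbert space completion for $\|\cdot\|_\omega$, and
$$\delta_\omega(z):=\mathcal E(\omega)-2\ell_\omega(z)+\|z\|_\omega^2=\|z-z_\omega\|_\omega^2 .$$
If $a\in M$ is unitary and $\omega^a=\omega(a^*\cdot a)$, then $\delta_{\omega^a}(z)=\delta_\omega(a^*za)$, because every $E_{(j)}$ is $M$-bimodular.

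Put
$$\nu=\omega_\xi+\psi,\qquad\sigma=\nu+\omega_{y\xi}+\sum_i\nu^{a_i},\qquad\varrho=\sigma(1)^{1/2}\le(2+2m+L^2)^{1/2}\|\xi\| .$$
Choose $z$ with $\delta_\sigma(z)\le(1-\log2)\varrho^2$. Both $\ell_\omega(z)$ and $\|z\|^2_\omega$ are additive in $\omega$. So (4) shows that, for every $\omega\le\sigma$,
$$\delta_\omega(z)\le\delta_\omega(z)+\delta_{\sigma-\omega}(z)\le\delta_\sigma(z)+\varrho^2\log2\le\varrho^2. \tag{7}$$
Apply this to $\psi$, $\nu$ and $\nu^{a_i}$. Since $\mathcal E(\psi)=0$ and $\mathcal E(\nu)\le F(\xi)^2$, we get
$$\|z\|_\psi\le\varrho,\qquad\|z\|_\nu\le F(\xi)+\varrho,\qquad\|z-a_i^*za_i\|_\nu\le2\varrho. \tag{8}$$

Let $w=z^\circ$. The map $z\mapsto z^\circ$ contracts each $|\cdot|_\omega$ and commutes with conjugation by $a_i$. By (5), $|\cdot|_{\omega_\xi}\le\|\cdot\|_\nu$. Hence (8) gives
$$|w|_\psi\le\varrho,\qquad|w|_{\omega_\xi}\le F(\xi)+\varrho,\qquad|w-a_i^*wa_i|_{\omega_\xi}\le2\varrho. \tag{9}$$

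Next apply (7) to $\omega_{y\xi}$. As $\ell_{\omega_{y\xi}}(z)=\ell_{\omega_{y\xi}}(w)$, we obtain $F(y\xi)^2\le\varrho^2+2F(y\xi)\|w\|_{\omega_{y\xi}}$. Together with (5) and (9), this gives
$$F(y\xi)\le\varrho+2\|w\|_{\omega_{y\xi}}\le3\varrho+2|w|_{\omega_{y\xi}}. \tag{10}$$

For a vector $\eta$, the number $|w|_{\omega_\eta}$ is the norm of
$$w\otimes\eta:=\big(w_j(\lambda)\otimes\eta,\ \lambda^{-1/2}w_j(\lambda)^*\otimes\eta\big)_{j,\lambda}$$
in a direct integral of the spaces $\mathcal H_{t_j,t_{j+1}}$. The vectors $w\otimes a_ic_i\xi$ and $a_ic_i(w\otimes\xi)$ are at distance $|w-a_i^*wa_i|_{\omega_\xi}$. By Claim 5.1a and (9),
$$|w|_{\omega_{y\xi}}\le\|y\|_{\min}\big(F(\xi)+\varrho\big)+2L\varrho .$$
Substitution in (10) gives $F(y\xi)\le2\|y\|_{\min}F(\xi)+(3+6L)\varrho$. □

We now iterate. Consider the polynomials
$$f_n(t)=\sum_{j=n}^{2n}\binom{2n}jt^j(1-t)^{2n-j}=t^ng_n(t).$$
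On $[0,1]$ we have $0\le f_n(t)\le\min(1,(4t)^n)$. Also $f_n$ converges pointwise to a function $f$ that equals $1$ on $(1/2,1]$.

In a smooth module, take $\xi\in\mathcal D$ and put $\xi_k=u^{n-k}g_n(u)\xi$ for $0\le k\le n$. Then $\|\xi_k\|\le4^k\|\xi\|$ and $\xi_{k-1}=u\xi_k$. By Claim 5.1c,
$$F(f_n(u)\xi)\le8^{-n}F(\xi_n)+K_u\sum_{k\ge1}8^{1-k}4^k\|\xi\|=8^{-n}F(\xi_n)+8K_u\|\xi\| .$$
The element $g_n(u)$ is a linear combination of elementary unitary tensors, and the sum of the moduli of its coefficients grows at most exponentially in $n$. By Claim 5.1b and the Cauchy–Schwarz inequality, $\omega_{\xi_n}$ is dominated by a flat functional whose mass grows at most exponentially. So (3) gives $F(\xi_n)=O(4^n\sqrt n)$.

By lower semicontinuity, $F(f(u)\xi)\le8K_u\|\xi\|$, first for $\xi\in\mathcal D$ and then for all $\xi$. Since $fh=h$, the proposition holds for smooth modules with $K=8K_u$.

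An arbitrary module is a direct summand of a module on $L^2(N)\otimes\ell^2$. By Kaplansky's theorem, the images of the free generators of $C$ are strong limits of unitaries in $\mathcal R$. The corresponding operators $h(u)$ converge strongly, and lower semicontinuity finishes the proof. ∎

## §6. The completion of a free product.

**Theorem 6.1.** *Let $A_1,A_2$ be unital, separable, nuclear C\*-algebras with normally faithful states. Let*
$$(\mathfrak A,\phi)=(A_1,\phi_1)*(A_2,\phi_2),\qquad(M,\phi)=(M_1,\phi_1)*(M_2,\phi_2)$$
*be the reduced free product and the von Neumann algebra it generates. If a bounded sequence $x_n\in\mathfrak A$ tends strongly to $0$ in $M$, then $\|x_ny\|\to0$ for every $y\in\mathcal I(\mathfrak A)$.*

*Consequently, if $M$ is a non-injective factor, then $\widehat{\mathfrak A}=M$, with the \*-strong topology on its unit ball.*

*Proof.* Write $\mathcal I=\mathcal I(\mathfrak A)$. Let $H$ be the free product Hilbert space, and let $Q$ be the projection onto the tensors whose first letter comes from $A_1$. The following claim is known (see [16]), and we include a short proof.

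**Claim 6.1a.** *The algebra $\mathfrak B=C^*(\mathfrak A,Q)$ is nuclear.*

*Proof.* Put $p_1=1-Q$ and $p_2=Q$. Then $p_iap_i=\phi_i(a)p_i$ for $a\in A_i$. So $B_i=C^*(A_i,p_i)$ is an extension of a quotient of $A_i$ by an elementary ideal, and it is nuclear. Hence $G=G_1\oplus G_2$ is nuclear, where $G_i=(1-p_i)B_i(1-p_i)$.

Let $X$ be the closed span of $A_1^\circ G_2+A_2^\circ G_1$. Using $(1-p_i)B_ip_i=\overline{A_i^\circ p_i}$, we find that $GXG\subseteq X$ and $X^*X\subseteq G$. Moreover $G$ and $X$ generate $\mathfrak B$. So $\mathfrak B$ is a quotient of the Toeplitz–Pimsner algebra of a correspondence over $G$, which is nuclear [4, §4.6]. □

Let $P_d$ be the projection of $\mathfrak A$ onto the closed span of the reduced words of length $d$. Ricard and Xu [28] proved that $\|P_d\|\le\max(1,4d)$. So for $0<r<1$ the series $T_r=\sum_dr^dP_d$ converges in norm. The map $T_r$ is the free product of the maps $r\,\mathrm{id}+(1-r)\phi_i$. It is unital and completely positive, it extends normally to $M$, and $T_r\to\mathrm{id}$ pointwise on $\mathfrak A$ as $r\to1$.

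**Claim 6.1b.** *If $e_n\in\mathfrak A$ are positive contractions with $\phi(e_n)\to0$, then $\|T_r(e_n)y\|\to0$ for all $y\in\mathcal I$.*

*Proof.* Let $\mathcal L$ be the space of bounded sequences $(x_n)$, consisting of linear combinations of reduced words of bounded length, such that $\|x_n^*\Omega\|\to0$. As $\Omega$ is separating for $M$, we have $x_n^*\to0$ strongly. So $\mathcal L$ is invariant under left multiplication by $A_1$ and $A_2$.

Let $x$ be a combination of reduced words of length at most $d$. Write $x=\phi(x)+x^{(1)}+x^{(2)}$ according to the first letter. For $\eta\in p_iH$ we have $x^{(i)*}\eta=x^{(i)*}\Omega\otimes\eta$. Summing over the lengths gives $\|p_ix^{(i)}\|\le d\|x^*\Omega\|$. Therefore
$$\|Qx-x^{(1)}\|\le(2d+1)\|x^*\Omega\| .$$
It follows that the closure of $\mathcal L$ in $B(H)_\infty$ is invariant under left multiplication by $Q$, and hence by $\mathfrak B$. This closure is contained in $\mathfrak A_\infty$.

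So for $x\in\mathcal L$, the formula $b\mapsto x^*bx$ defines a completely positive map $\mathfrak B\to\mathfrak A_\infty$. By Claim 6.1a its restriction to $\mathfrak A$ is nuclear. Thus $x_n^*yy^*x_n\to0$ for $y\in\mathcal I$. For each $d$, the self-adjoint sequence $(P_d(e_n))_n$ lies in the closure of $\mathcal L$, so $P_d(e_n)y\to0$. Now sum over $d$. □

Let $\|\cdot\|_{\rm nor}$ be the supremum of the seminorms on $\mathfrak A\otimes_{\max}C$ given by representations whose restriction to $\mathfrak A$ extends normally to $M$.

**Claim 6.1c.** *We have $\|y\|=\|y\|_{\rm nor}$ for $y\in\mathcal I$.*

*Proof.* We may assume that $y$ is self-adjoint. For a contraction $w\in\mathcal I$ and a state $f$ on $\mathfrak A\otimes_{\max}C$, consider the positive functional
$$g=f\big(w^*(T_r\otimes\mathrm{id})(\cdot)\,w\big).$$
By Claim 6.1b, $g(e_n)\to0$ whenever $e_n\in\mathfrak A$ are positive contractions with $\phi(e_n)\to0$. So $g|_{\mathfrak A}$ extends normally to $M$, and the same is true of the restriction to $\mathfrak A$ of the GNS representation of $g$. Hence $|g(y)|\le\|y\|_{\rm nor}$.

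The element $(T_r\otimes\mathrm{id})y$ belongs to $\mathcal I$. Taking the supremum over $f$ and $w$ therefore gives $\|(T_r\otimes\mathrm{id})y\|\le\|y\|_{\rm nor}$. Let $r\to1$. □

Now take $N=M*\Gamma$ as in §5. For small $t>0$ put $U_i=\exp(\mathrm itS_1^i)$ and $r=|\tau(U_i)|^2$. Then $r<1$, and $r\to1$ as $t\to0$. As in [19], the maps $a\mapsto U_iaU_i^*$ on $M_i$ extend to a state-preserving embedding $\alpha:M\to N$. The expectation $E_0$ acts letter by letter on the image of a reduced word, and so
$$E_0\circ\alpha=T_r .$$
The algebra $\alpha(M)$ is invariant under the modular group. Thus there is a normal unital completely positive map $\Phi:N\to M$ such that $\alpha\circ\Phi$ is the $\phi$-preserving expectation onto $\alpha(M)$. Since $T_r$ is self-adjoint on $L^2(M)$, we have $\Phi|_M=T_r$.

Let $\mathcal H_0$ be a separable Hilbert space with a normal representation of $M$ and a commuting representation of $C$. The minimal Stinespring dilation of $\Phi$ gives a module $\mathcal H$ and an isometry $V:\mathcal H_0\to\mathcal H$ intertwining the actions of $C$, with
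$$V^*xV=\Phi(x)\quad(x\in N),\qquad\alpha(a)V=Va\quad(a\in M).$$
For $a\in\mathfrak A$,
$$\|aV-Va\|^2\le\|T_r(a^*a)-T_r(a^*)a-a^*T_r(a)+a^*a\| .$$
Hence for each $y\in\mathfrak A\otimes_{\max}C$ we have $\|yV-Vy\|\to0$ as $r\to1$, uniformly in $\mathcal H_0$.

Fix a contraction $y\in\mathcal I$ and $\epsilon>0$. Fix $r$ so that $\|yV-Vy\|\le\epsilon$ for all $\mathcal H_0$. By approximating an approximate unit of $\mathcal I$, choose $u$ as in Proposition 5.1 with $\|(1-u)y\|\le\epsilon$. Then $\|(1-h(u))y\|\le2\epsilon$.

For a unit vector $\xi\in\mathcal H_0$, put $\zeta=h(u)yV\xi$. We have
$$\|\zeta-Vy\xi\|\le3\epsilon,\qquad\mathcal E(\omega_\zeta)\le K^2 .$$
Monotonicity of relative entropy, applied to the two-point measurement $(b,1-b)$, gives
$$\beta\,\omega(b)\le\mathcal E(\omega)+e^\beta\omega(E_0b)\qquad(0\le b\le1,\ \beta>0).$$
We may assume that $\|x_n\|\le1$. Put $e_n=x_n^*x_n$, and take $\omega=\omega_\zeta$ and $b=\alpha(e_n)$. Then
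$$\|x_ny\xi\|=\|\alpha(e_n)^{1/2}Vy\xi\|\le3\epsilon+\beta^{-1/2}\Big(K^2+e^\beta\|T_r(e_n)h(u)y\|\Big)^{1/2}.$$
The right side does not depend on $\mathcal H_0$ or $\xi$, and $h(u)y\in\mathcal I$. By Claims 6.1b and 6.1c,
$$\limsup_n\|x_ny\|\le3\epsilon+K\beta^{-1/2}.$$
Letting $\beta\to\infty$ and then $\epsilon\to0$ proves the first assertion.

It follows that bounded \*-strongly convergent sequences in $\mathfrak A$ converge strictly. This gives a unital homomorphism $M\to\widehat{\mathfrak A}$, continuous on the unit ball from the \*-strong to the strict topology. If $M$ is a non-injective factor, then $\mathfrak A$ is not nuclear, so $\mathcal I\neq0$. A faithful nondegenerate representation of $\mathcal I$ then gives a faithful normal representation of $M$. So strict convergence implies \*-strong convergence on bounded sets, and $M=\widehat{\mathfrak A}$. ∎

**Corollary 6.2.** *Let $\mathfrak A$ and $\mathfrak A'$ be purely infinite, simple reduced free products as in Theorem 6.1, with all free factors different from $\mathbb C$. Let $M$ and $M'$ be their von Neumann algebras. Then $\mathfrak A\cong\mathfrak A'$ if and only if $M\cong M'$ and $\mathfrak A$ and $\mathfrak A'$ are unitally KK-equivalent. If the free factors satisfy the UCT, the last condition means that the triples $(K_0,[1],K_1)$ are isomorphic.*

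*Proof.* The algebra $\mathfrak A$ is exact by Dykema's theorem [4, Corollary 4.8.3]. By Germain [14], its suspension is KK-equivalent to the mapping cone of $\mathbb C\to A_1\oplus A_2$. So $\mathfrak A\in\mathcal P$, and $\mathfrak A$ satisfies the UCT if the $A_i$ do.

Ueda [35] proved that, unless both $M_i$ are two dimensional, $M$ is the direct sum of a finite dimensional algebra and a diffuse full factor. As $\mathfrak A$ has no finite dimensional representations, $M$ is a non-injective factor. An isomorphism of von Neumann algebras is a homeomorphism for the \*-strong topologies on the unit balls. Now apply Theorems 6.1 and 3.1. ∎

For $0<\lambda<1$, let $\psi_\lambda$ be the state on $M_2(\mathbb C)$ with density $\operatorname{diag}(1,\lambda)/(1+\lambda)$.

**Examples 6.3.** *Let $P$ be a unital, separable, nuclear C\*-algebra with a normally faithful state $\phi_P$. Let $\mu$ be an atomless probability measure of full support on a compact metric space $X$, and let*
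$$\mathfrak A=(P\otimes M_2(\mathbb C),\phi_P\otimes\psi_\lambda)*(C(X),\mu).$$

(i) *For fixed $P$, $\phi_P$ and $\lambda$, the isomorphism class of $\mathfrak A$ depends only on the reduced K-groups of $X$.*

(ii) *For $P=\mathbb C$ and $X=[0,1]$, the algebras obtained as $\lambda$ varies are unitally KK-equivalent and pairwise non-isomorphic.*

(iii) *For every unital Kirchberg algebra and every $0<\lambda<1$, some algebra in $\mathcal P$ is unitally KK-equivalent to that Kirchberg algebra and has a factor of type $\mathrm{III}_\lambda$ as its completion.*

*Proof.* Dykema showed that $\mathfrak A$ is purely infinite and simple [7, Examples 3.2]. Its von Neumann algebra does not depend on $(X,\mu)$, because $L^\infty(X,\mu)\cong L^\infty[0,1]$ by a state-preserving isomorphism. Evaluation at a point $x_0$ splits the inclusion $\mathbb C\to C(X)$. So by [14], $\mathfrak A$ is KK-equivalent to $(P\otimes M_2(\mathbb C))\oplus C_0(X\setminus\{x_0\})$, with $[1]$ corresponding to $([1],0)$. Now (i) follows from Corollary 6.2.

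In case (ii), the von Neumann algebra is a factor of type $\mathrm{III}_\lambda$ [27], and Corollary 6.2 applies again. Statement (iii) follows from this by Theorem 4.2. ∎
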